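\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Mass formulas and kissing numbers of unimodular lattices]
{Mass formulas and kissing numbers of unimodular hermitian and quadratic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mass formula computes the average number of short vectors in a genus. Conway and Thompson deduced from it that there are unimodular lattices of rank $n$ with minimum about $n/2\pi e$. Such an average does not tell how many minimal vectors a single lattice of the genus can have.

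Let $E$ be $\Q$ or an imaginary quadratic field. We prove that every genus of positive definite unimodular lattices of rank $n$ over the integers of $E$ contains a lattice with $\exp(n^{1-o(1)})$ minimal vectors. This lattice can be chosen so that its minimum is asymptotically that of Conway and Thompson. The exponent $1$ is best possible. The proof combines a construction over finite fields of characteristic $2$ with a mass formula for the lattices containing a given sublattice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two definite lattices in the same genus are isometric at every place, and yet they may be very different as sphere packings. The main tool for finding out what a genus contains is the mass formula. Its local factors were computed by W. T. Gan and J.-K. Yu \cite{GY} outside certain dyadic cases, and S. Cho \cite{Cho} treated a class of ramified hermitian lattices in residue characteristic $2$.

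The classical application to packings is the theorem of Conway and Thompson \cite[Chapter II, \S 9]{MH}: there are unimodular $\Z$-lattices of rank $n$ with minimum at least $(1+o(1))\,n/2\pi e$. W. van Woerden \cite{vW} extended it to other genera. In this paper we study the second basic invariant of a packing, namely the \textit{kissing number} $\tau(L)$, which is the number of minimal vectors of $L$. How large can it be in a given genus?

For over sixty years the best established lower bound, even among all Euclidean lattices, was $\exp(c\log^2 n)$. It comes from the lattices of Barnes and Wall \cite{BW}, which are even unimodular, after scaling, when $n\geq 8$ is an odd power of $2$. An exponential bound was announced by S. Vl\u{a}du\c{t} \cite{Vl}, but the argument was shown to be invalid in \cite{BGS}. Recently T. Laarhoven and S. D. Kominers \cite{LK} obtained $\exp((2-o(1))\sqrt n)$, building on \cite{BP}. Related constructions appear in \cite{BHLS} and \cite{DNR}. These works do not prescribe the genus. For unimodular lattices we know of no earlier bound of larger order than $\exp(O(\log^2n))$.

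Our purpose is to determine the exponent of growth in every unimodular genus. Let $E$ be $\Q$ or an imaginary quadratic field of discriminant $d_E$, and put
\[
c_{\Q}=\frac1{2\pi e},\qquad c_E=\frac{\sqrt{|d_E|}}{2\pi e}\quad (E\neq\Q).
\]
We prove that there is a constant $C=C(E)$ with the following property. \textit{Given any genus of positive definite unimodular lattices of rank $n$ over the integers of $E$, and any even integer $\mu$ with $C\le\mu\le c_En-C$, the genus contains a lattice $L$ of minimum $\mu$ such that}
\begin{equation}\label{main}
\log\tau(L)\ \geq\ \mu\cdot\exp\left(-C(\log\mu)^{2/3}(\log\log\mu)^{1/3}\right).
\end{equation}
In particular, for all large $n$ divisible by $8$, there is an even unimodular lattice of rank $n$ with minimum $n/2\pi e-O(1)$ and kissing number $\exp(n^{1-o(1)})$. In the other direction, $\log\tau(L)\le 4\mu\log(2n+1)$ always holds. There is no restriction on the behavior of the prime $2$ in $E$. We do not obtain a bound of the form $\exp(cn)$, and our proof does not exhibit $L$ explicitly.

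We now describe the argument and the sources of its ingredients. Let $U$ be a finite field of characteristic $2$, and consider the $k$-element subsets of $U$ whose first $1.1k$ power sums take prescribed values. Only the odd power sums impose conditions. So the pigeonhole principle gives many such subsets, provided that $|U|$ is a large power of $k$. After one more congruence, their characteristic functions are minimal vectors of the lattice they span. Arguments of this kind are used by S. Khot \cite{Kh} and D. Micciancio \cite{Mi}. The drawback is that the lattice lies in $\Z^U$, whose rank is far larger than $k$.

We lower the rank to $k^{1+o(1)}$ by recording only the push-forwards of a function on $U$ along a small family of linear projections. The projections come from the codes of Parvaresh and Vardy \cite{PV}. They nearly preserve the size of small sets, by a theorem of Guruswami, Umans and Vadhan \cite{GUV}. They also determine the power sums, as in Umans' algorithm for evaluating polynomials \cite{Um}. The difficulty is that an integral combination of many subsets could have sparse push-forwards without being sparse itself. We therefore arrange the projections as products of commuting factors, and we prove a gluing lemma: a compatible family of sparse functions always comes from one sparse function on $U$. Its proof corrects errors in rounds, in the spirit of the decoding of expander codes \cite{SS}. Nearly optimal exponents for a related problem, the hardness of approximating the shortest vector, were obtained by Hair and Sahai \cite{HS}; we do not use their construction.

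The resulting lattice $M$ need not be unimodular. We rescale it, embed it in a member of the given genus, and average over the adelic isometries which fix $M$ pointwise. Averages of this type occur in Siegel's formula for Jacobi forms \cite{Ar}. A Poisson summation shows that the presence of $M$ increases the Gaussian sum over the remaining vectors by at most a bounded factor, compared with the volume term. The local factors enter only through an upper bound for Gauss sums, which is why all primes can be handled at once.

The principal statements are Theorem \ref{thmM}, which constructs $M$, Theorem \ref{thmembed}, which prescribes the short vectors of a lattice in a genus, and Theorem \ref{thmmain}, which is \eqref{main}. Section 2 fixes notation and collects facts about unimodular lattices. Section 3 contains the construction, Section 4 the averaging argument, and Section 5 the final bounds. The gluing lemma is proved in Appendix A. Appendix B works out the averaging formula in the simplest case.

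\section{Notations and the structure of unimodular lattices}

\subsection{Notations}
\begin{itemize}
\item $E$ is $\Q$ or an imaginary quadratic field, and $B$ is its ring of integers. The constants $C, C_0, C_1$ depend only on $E$.
\item A $B$-lattice $(L,h)$ carries a positive definite hermitian form $h:L\times L\to B$. When $E=\Q$ this is a symmetric bilinear form. We put $V=L\otimes\Q$, $n=\dim_EV$ and $m=\dim_\Q V$. We call $L$ \textit{unimodular} if $L=\{x\in V: h(x,L)\subset B\}$.
\item $Q(x)=h(x,x)$ is the norm of $x$. The \textit{minimum} of $L$ is the least norm of a nonzero vector, and $\tau(L)$ is the number of vectors attaining it. A lattice is \textit{even} if all norms are even.
\item $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$, and $L^{\#}$ is the dual of $L$ with respect to $\langle\ ,\ \rangle$. Volumes in $V\otimes\mathbb R$ are taken with respect to $\langle\ ,\ \rangle$.
\item We put $D=\delta=2$ if $E=\Q$, and $D=|d_E|$, $\delta=\sqrt{|d_E|}$ otherwise. If $L$ is unimodular, then $DL^{\#}\subset L$ and $L$ has covolume $\delta^{m/2}$. Note that $c_En=m\delta/4\pi e$.
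\item For a $\Z$-lattice $M$ with a positive definite integral symmetric form, $M_B$ is $M\otimes B$ with the hermitian extension of that form.
\item $\Theta_L(y)=\sum_{x\in L}e^{-2\pi yQ(x)}$ for $y>0$.
\item For an integer-valued function $\nu$ on a finite set, $\|\nu\|_0$ is the size of its support, $\|\nu\|_1=\sum|\nu(u)|$, and $|\nu|^2=\sum\nu(u)^2$. Thus $\|\nu\|_0\le\|\nu\|_1\le|\nu|^2$. The push-forward along a map $\pi$ is $(\pi_*\nu)(s)=\sum_{\pi(u)=s}\nu(u)$.
\item $\Av$ denotes the average over a finite set with the uniform measure.
\end{itemize}

\subsection{Short vectors}
The first lemma uses the polynomial method, as in \cite{RS}.

\begin{Lem}\label{count}
Let $Q$ be a positive definite integer-valued quadratic form on $\Z^{\rho}$. For $j\geq1$, at most $(\rho+1)^{4j}$ vectors satisfy $Q(x)=j$.
\end{Lem}

\begin{proof}
To such a vector $x$ attach the polynomial $y\mapsto\prod_{i=-2j}^{2j-1}(\langle x,y\rangle-i)$. It is nonzero at $x$ and vanishes at all other vectors of norm $j$. So these polynomials are linearly independent. They lie in a space of dimension $\binom{\rho+4j}{4j}\le(\rho+1)^{4j}$.
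\end{proof}

\begin{Lem}\label{minB}
The lattices $M$ and $M_B$ have the same minimum.
\end{Lem}

\begin{proof}
Let $E\neq\Q$. Write $B=\Z+\Z\omega$, where $\omega$ has trace $0$ or $1$. Its norm is at least $1$. For $u,v\in M$, the norm $Q(u+\omega v)$ is at least $Q(u)+Q(v)$ in the first case and at least $\frac12(Q(u)+Q(v)+Q(u+v))$ in the second. If $(u,v)\neq(0,0)$, then at least two of $u,v,u+v$ are nonzero.
\end{proof}

\subsection{Primitive embeddings}
Let $\mathbb H$ be the plane over $B_p=B\otimes\Z_p$ with Gram matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We use the following known fact: \textit{every unimodular $B_p$-lattice of rank at least $5$ has $\mathbb H$ as an orthogonal summand.}

For $E=\Q$, see \cite[92:1 and 93:18]{OM}. If $p$ is split or inert in $E$, there is only one unimodular lattice of each rank; see \cite[\S 7]{J} for the inert case. If $p$ is odd and ramified, the lattice has an orthogonal basis, so it comes from a unimodular $\Z_p$-lattice. If $p=2$ is ramified, see \cite[Proposition 10.3]{J} or \cite[Theorem 2.2]{Cho}.

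\begin{Lem}\label{prim}
Let $M$ be an even positive definite $\Z$-lattice of rank $r\le n/2-3$. Every genus of unimodular $B$-lattices of rank $n$ contains a lattice $L$ such that $L\cap W\cong M_B$ for some $E$-subspace $W\subset V$.
\end{Lem}

\begin{proof}
Let $L'$ belong to the genus. By the fact above, each $L'_p$ has $\mathbb H^r$ as an orthogonal summand. Since $M$ is even, its Gram matrix is $T+{}^tT$ for an integral matrix $T$. The map $x\mapsto(x,Tx)$ is an isometry from $M_B\otimes\Z_p$ onto a direct summand of the module $\mathbb H^r=B_p^r\oplus B_p^r$. Call the resulting embedding into $L'_p$ by the name $\iota_p$.

By the Hasse principle for quadratic and hermitian spaces, there is an isometric embedding $\iota:M\otimes E\to V$. Let $W$ be its image. For almost all $p$ we have $L'_p\cap W_p=\iota(M_B)_p$, and there we put $g_p=1$. At each remaining prime, Witt's theorem gives an isometry $g_p$ of $V_p$ with $g_p\iota_p=\iota$. The lattice $L$ with localizations $g_pL'_p$ has the required property.
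\end{proof}

\section{The construction of a lattice with many minimal vectors}

Throughout this section and Appendix A, we fix an integer $d\geq2$ and two powers of $2$, denoted by $q$ and $H$, such that
\begin{equation}\label{param}
H\geq2,\qquad \frac{q}{4000d^8}<H\le\frac q{2000d^8}.
\end{equation}
We put
\[
\ell=d^2,\qquad R=q^{20\ell},\qquad K=H^{\ell},\qquad \eta=\frac1{100d^4}.
\]

\subsection{The Parvaresh--Vardy maps}
Let $U=\F_q(\theta)$ be the field with $R$ elements. For $u\in U$, let $f_u\in\F_q[Z]$ be the polynomial of degree less than $20\ell$ with $f_u(\theta)=u$. For $z\in\F_q$, define
\[
\Gamma_z:U\longrightarrow\F_q^{\ell},\qquad \Gamma_z(u)=\bigl(f_{u^{H^i}}(z)\bigr)_{0\le i<\ell}.
\]
This map is $\F_2$-linear because $H$ is a power of $2$.

For $0\le j<K$, write $j=\sum_ij_iH^i$ with $0\le j_i<H$, and put
\[
F_{u,j}=\prod_{0\le i<\ell}\bigl(f_{u^{H^i}}\bigr)^{j_i}\in\F_q[Z],
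\]
with the convention $0^0=1$. We have
\begin{equation}\label{F}
F_{u,j}(\theta)=u^j,\qquad \deg F_{u,j}\le20\ell^2H\le\eta q.
\end{equation}
Moreover, $F_{u,j}(z)$ depends on $u$ only through $\Gamma_z(u)$.

The next lemma is the expansion theorem of \cite{GUV}. We include a short proof.

\begin{Lem}\label{guv}
If $S\subset U$ and $|S|\le K$, then $\Av_{z\in\F_q}|\Gamma_z(S)|\geq(1-\eta)|S|$.
\end{Lem}

\begin{proof}
Consider the square matrix $(F_{u,j})$, where $u\in S$ and $0\le j<|S|$. Its determinant has degree at most $\eta q|S|$. It is nonzero, since its value at $\theta$ is a Vandermonde determinant. At $z\in\F_q$ the matrix has at most $|\Gamma_z(S)|$ distinct rows. Hence the determinant vanishes at $z$ to order at least $|S|-|\Gamma_z(S)|$. Now sum over $z$.
\end{proof}

\subsection{Construction of the projections}

\begin{Lem}\label{G}
There is an $\F_2$-subspace $G\subset U$ with $q^{\ell+1}$ elements such that $\Gamma_z(G)=\Gamma_z(U)$ for all $z\in\F_q$.
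\end{Lem}

\begin{proof}
Fewer than $q^{\ell+1}$ nonzero linear forms $U\to\F_2$ factor through some $\Gamma_z$. Each of them vanishes on a random subspace of size $q^{\ell+1}$ with probability at most $q^{-\ell-1}$. So there is such a subspace $G$ on which none of them vanishes.
\end{proof}

Fix a decomposition of $\F_2$-vector spaces
\[
U=G\oplus X_1\oplus\cdots\oplus X_d,\qquad |X_j|\le q^{20d}.
\]
For $1\le j\le d$ and $z\in\F_q$, choose a linear map $\rho_{j,z}:U\to U$ with the following properties: it is the identity on $G$ and on $X_i$ for $i\neq j$, it maps $X_j$ into $G$, and
\begin{equation}\label{rho}
\Gamma_z\circ\rho_{j,z}=\Gamma_z.
\end{equation}
This is possible by Lemma \ref{G}. The maps $\rho_{i,z}$ and $\rho_{j,z'}$ commute when $i\ne j$.

\begin{Lem}\label{step}
Let $S\subset U$ and $\nu\in\Z^U$ satisfy $|S|\le K$ and $\|\nu\|_0\le K$. Then for each $j$,
\[
\Av_z|\rho_{j,z}(S)|\geq(1-\eta)|S|,\qquad \Av_z\|(\rho_{j,z})_*\nu\|_0\geq(1-2\eta)\|\nu\|_0.
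\]
\end{Lem}

\begin{proof}
The first inequality follows from \eqref{rho} and Lemma \ref{guv}. For the second, take $S=\supp\nu$. At least $2|\rho_{j,z}(S)|-|S|$ points have exactly one preimage in $S$, and the push-forward is nonzero at these points.
\end{proof}

For $I\subset\{1,\dots,d\}$ and $\gamma=(z_1,\dots,z_d)\in\F_q^d$, put
\[
U_I=G\oplus\bigoplus_{i\in I}X_i,\qquad \pi_{I,\gamma}=\prod_{j\notin I}\rho_{j,z_j}.
\]
Thus $\pi_{I,\gamma}$ is a projection of $U$ onto $U_I$. It preserves the $X_i$-components for $i\in I$, and it does not depend on the $z_i$ with $i\in I$. We abbreviate $\pi_{\emptyset,\gamma}$ to $\pi_\gamma$. Note that $\pi_\gamma\circ\pi_{I,\gamma}=\pi_\gamma$.

\subsection{Compatible systems}
From now on, $I$ has at most two elements. The number of pairs $(I,\gamma)$ is
\[
w=\left(1+d+\binom d2\right)q^d\le d^2q^d.
\]
We work in the standard Euclidean lattice
\[
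\Z^N=\bigoplus_{I,\gamma}\Z^{U_I},\qquad N\le d^2q^{d^2+41d+1}.
\]
The components of $x\in\Z^N$ are written $x_{I,\gamma}$, and we put $x_\gamma=x_{\emptyset,\gamma}$ and $s(x)=\max_{I,\gamma}\|x_{I,\gamma}\|_0$.

\begin{Def}
An element $x\in\Z^N$ is a \textit{compatible system} if, for all $(I,\gamma)$ and all $j\in I$,
\begin{enumerate}
\item[a)] $x_{I,\gamma}$ does not depend on the coordinate $z_j$ of $\gamma$;
\item[b)] $(\rho_{j,z_j})_*x_{I,\gamma}=x_{I\setminus\{j\},\gamma}$.
\end{enumerate}
\end{Def}

The compatible systems form a subgroup of $\Z^N$. It contains the image of
\[
A:\Z^U\longrightarrow\Z^N,\qquad (A\nu)_{I,\gamma}=(\pi_{I,\gamma})_*\nu.
\]
The next lemma is an instance of the passage from expansion to $\ell_1$-isometry in \cite{BGIKS}.

\begin{Lem}\label{rip}
If $\|\nu\|_0\le K$, then $\|A\nu\|_1\geq0.99\,w\|\nu\|_1$.
\end{Lem}

\begin{proof}
Let $S_i=\{u:|\nu(u)|\geq i\}$ for $i\geq1$, so that $\|\nu\|_1=\sum_i|S_i|$. On each fiber of $\pi_\gamma$ we have $|\sum\nu(u)|\geq2\max|\nu(u)|-\sum|\nu(u)|$. Hence
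\[
\|(\pi_{I,\gamma})_*\nu\|_1\geq\|(\pi_\gamma)_*\nu\|_1\geq\sum_i\bigl(2|\pi_\gamma(S_i)|-|S_i|\bigr).
\]
Applying Lemma \ref{step} $d$ times gives $\Av_\gamma|\pi_\gamma(S_i)|\geq(1-d\eta)|S_i|$. Finally, $2d\eta\le0.01$.
\end{proof}

The following gluing lemma is the key to the construction. We prove it in Appendix A.

\begin{Lem}\label{glue}
Let $x$ be a compatible system with $s(x)\le K/2$. Then $x=A\nu$ for some $\nu\in\Z^U$ with $\|\nu\|_0\le2s(x)$.
\end{Lem}

We also need to recover the power sums of $\nu$ from $A\nu$.

\begin{Lem}\label{sums}
For each $0\le j<K$ there is a homomorphism $\sigma_j:\Z^N\to U$ such that $\sigma_j(A\nu)=\sum_u\nu(u)u^j$ for all $\nu\in\Z^U$.
\end{Lem}

\begin{proof}
By Lagrange interpolation, there are $a_z\in U$ such that $F(\theta)=\sum_{z\in\F_q}a_zF(z)$ whenever $\deg F<q$. Write $\bar z=(z,\dots,z)\in\F_q^d$, and put
\[
\sigma_j(x)=\sum_{z\in\F_q}a_z\sum_{g\in G}x_{\bar z}(g)F_{g,j}(z).
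\]
By \eqref{rho} we have $\Gamma_z\circ\pi_{\bar z}=\Gamma_z$, so $F_{\pi_{\bar z}(u),j}(z)=F_{u,j}(z)$. The claim now follows from \eqref{F}.
\end{proof}

\subsection{The lattice $M$}

\begin{Thm}\label{thmM}
Put $k=\lfloor K/3w\rfloor$, and assume that $k\geq100$. There are a subgroup $M\subset\Z^N$ and a homomorphism $\varphi:M\to\Z$ with the following properties.
\begin{enumerate}
\item[a)] At least $e^k$ vectors $x\in M$ satisfy $\varphi(x)=1$ and $|x|^2=kw$.
\item[b)] If $\varphi(x)\neq0$, then $|x|^2\geq kw$.
\item[c)] If $\varphi(x)=0$ and $x\neq0$, then $|x|^2>1.05\,kw$.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) Call a $k$-element set $S\subset U$ \textit{separated} if every $\pi_\gamma$ is injective on $S$. Then every $\pi_{I,\gamma}$ is injective on $S$. So each component of $A1_S$ is the characteristic function of a $k$-element set, and $|A1_S|^2=kw$.

Choose the elements of $S$ one at a time. At each stage at most $kq^dR/|G|\le R/2$ elements of $U$ are forbidden. Since $2k\le K\le R^{1/20}$, the number of separated sets is at least
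\[
(R/2)^k/k!\geq(R/2k)^k\geq R^{0.95k}.
\]
Distinct separated sets give distinct vectors $A1_S$, by Lemma \ref{rip}.

(2) Let $\sigma=(\sigma_j)$, where $j$ runs over the odd integers with $0<j<1.1k$. This homomorphism takes at most $R^{0.56k}$ values. Let $\mathcal B$ be the set of nonzero compatible systems $x$ such that $|x|^2\le1.05\,kw$, $\sigma(x)=0$, and the entries of each component of $x$ sum to zero. We claim that $|\mathcal B|\le R^{0.3k}$.

Let $x\in\mathcal B$. Then $s(x)\le|x|^2\le K/2$. By Lemma \ref{glue}, $x=A\nu$ with $\|\nu\|_0\le K$. By Lemma \ref{rip},
\[
\|\nu\|_1\le1.05k/0.99<1.1k.
\]
The sum $\sum_u\nu(u)u^j\in U$ vanishes for $j=0$ and for all odd $j<1.1k$. Squaring shows that it vanishes for all $0\le j<1.1k$. Since $\nu$ has fewer than $1.1k$ points in its support, the Vandermonde determinant gives $\nu=2\nu'$ with $\nu'\in\Z^U$. Using Lemma \ref{rip} again, we obtain
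\[
1.05\,kw\geq4|A\nu'|^2\geq3.96\,w\|\nu'\|_1.
\]
Thus $\|\nu'\|_1\le0.27k$. There are at most $(2R+1)^{0.27k}\le R^{0.3k}$ such functions $\nu'$, because $R\geq2^{20}$. This proves the claim.

(3) Choose a prime $P$ with $R^{0.3k}<P\le2R^{0.3k}$. The entries of an element of $\mathcal B$ have absolute value at most $K<P$, so it is nonzero modulo $P$. A random homomorphism $\Z^N\to\F_P$ kills it with probability $1/P$. Hence there is a homomorphism $\chi:\Z^N\to\F_P$ which has no zero in $\mathcal B$.

(4) By the pigeonhole principle, there is a set $\mathcal S$ of vectors $A1_S$, with $S$ separated, on which $(\sigma,\chi)$ is constant and which satisfies
\[
|\mathcal S|\geq\tfrac12R^{(0.95-0.56-0.3)k}\geq e^k.
\]
Let $M$ be the subgroup generated by $\mathcal S$. If $x=\sum_{v\in\mathcal S}a_vv$, then the entries of each component of $x$ sum to $k\sum a_v$. So $\varphi(x)=\sum a_v$ is well defined, and a) holds. We also get $|x|^2\geq\|x\|_1\geq|\varphi(x)|\,kw$, which gives b). If $\varphi(x)=0$, then $\sigma(x)=0$ and $\chi(x)=0$. Therefore $x\notin\mathcal B$, and c) follows.
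\end{proof}

\section{The mass formula relative to a sublattice}

\subsection{The averaging formula}
Let $\A$ be the ring of adeles of $\Q$. Let $\psi$ be the character of $\A/\Q$ whose real component is $x\mapsto e^{2\pi ix}$. For a $\Q$-vector space $Y$, we use the measure on $Y(\A)$ for which $Y(\A)/Y$ has volume $1$. We need the mass formula in the following form.

\begin{Thm}[Siegel, Weil {\cite[Th\'eor\`eme 5]{We}}]\label{SW}
Let $Y$ be a positive definite hermitian space over $E$ with $\dim_\Q Y>4$, and let $\mathbf G$ be its isometry group. For every Schwartz--Bruhat function $\Phi$ on $Y(\A)$,
\[
\int_{\mathbf G(\Q)\backslash\mathbf G(\A)}\ \sum_{0\neq u\in Y}\Phi(g^{-1}u)\,dg=\sum_{b\in\Q}\int_{Y(\A)}\Phi(u)\psi(bQ(u))\,du.
\]
Here $dg$ is the invariant probability measure, and the series on the right converges absolutely.
\end{Thm}

Let $L$ be unimodular of rank $n$. Let $W\subset V$ be an $E$-subspace of dimension at most $n/2-3$. Put $\Lambda=L\cap W$ and $Y=W^\perp$, and let $\mathbf G$ act trivially on $W$. For $g\in\mathbf G(\A)$, the lattice $gL$ belongs to the genus of $L$, and $gL\cap W=\Lambda$. For $t>0$, define
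\[
\mathcal E(t)=\int_{\mathbf G(\Q)\backslash\mathbf G(\A)}\ \sum_{x\in gL\setminus\Lambda}e^{-2\pi tQ(x)}\,dg.
\]
Let $\Phi$ be the function on $V(\A)$ which is the product of $e^{-2\pi tQ}$ at the real place and the characteristic function of $\widehat L=L\otimes\widehat\Z$.

\begin{Lem}\label{formula}
We have
\[
\mathcal E(t)=\sum_{b\in\Q}\ \sum_{v\in W}J(b,v),\qquad J(b,v)=\int_{V(\A)}\Phi(x)\,\psi\bigl(bQ(x)+\langle x,v\rangle\bigr)\,dx.
\]
\end{Lem}

\begin{proof}
Apply Theorem \ref{SW} to $u\mapsto\Phi(v+u)$ for each $v\in W$, and sum over $v$. This function is zero unless $v$ lies in the projection of $L$ to $W$. In that case it is $e^{-2\pi tQ(v)}$ times one of finitely many functions. So the double sum over $v$ and $b$ converges absolutely. Since $\psi(bQ(v))=1$ for $v\in W$, we obtain
\[
\mathcal E(t)=\sum_{b}\sum_{v\in W}\Phi_b(v),\qquad \Phi_b(v)=\int_{Y(\A)}\Phi(v+u)\psi(bQ(v+u))\,du.
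\]
The last formula defines a Schwartz--Bruhat function $\Phi_b$ on $W(\A)$. Poisson summation for $\Phi_b$ gives the result.
\end{proof}

\subsection{Estimates for the local factors}
From now on we take
\[
t=e/\delta,\qquad y_0=1/(D^4t).
\]

\begin{Lem}\label{bound}
We have $\mathcal E(t)\le C_0\,e^{-m/2}\,\Theta_\Lambda(y_0)$.
\end{Lem}

\begin{proof}
Write $b=a/c$ in lowest terms with $c>0$, and put $X=\sqrt{c^2+a^2/t^2}$.

The real factor of $J(b,v)$ is a Gaussian integral. Its absolute value is
\[
(t^2+b^2)^{-m/4}\exp\left(-\frac{2\pi tQ(v)}{t^2+b^2}\right)=t^{-m/2}\left(\frac cX\right)^{m/2}\exp\left(-\frac{2\pi Q(Dcv)}{D^2tX^2}\right).
\]

The finite factor is $\delta^{-m/2}$ times the mean over $\widehat L$ of $f(x)=\psi(bQ(x)+\langle x,v\rangle)$. For $x,y\in\widehat L$ we have $f(x+cy)=f(x)\psi(\langle y,cv\rangle)$. So the mean vanishes unless $cv\in L^{\#}$. In that case $Dcv\in L\cap W=\Lambda$, and $f$ is a function on $L/cL$. Then
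\[
|\Av_xf(x)|^2=\Av_y\Bigl(f(y)\Av_x\psi(b\langle x,y\rangle)\Bigr).
\]
The inner average vanishes unless $by\in L^{\#}$. Since $a$ is prime to $c$, this condition forces $y\in cL^{\#}$, and hence $Dy\in cL$. The proportion of such $y$ in $L/cL$ is at most $\min(1,D/c)^m$. Therefore $|\Av_xf(x)|\le\min(1,D/c)^{m/2}$.

Since $\min(c,D)/X\le\min(1,D/X)$, these two estimates give
\begin{equation}\label{term}
\sum_{v\in W}|J(b,v)|\le(\delta t)^{-m/2}\min(1,D/X)^{m/2}\,\Theta_\Lambda(y_0D^2/X^2).
\end{equation}
If $X\le D$, the last factor is at most $\Theta_\Lambda(y_0)$. Suppose that $X>D$, and let $\rho=\dim_\Q W$. By Poisson summation, $y^{\rho/2}\Theta_\Lambda(y)$ is nondecreasing in $y$. So the last factor is at most $(X/D)^\rho\,\Theta_\Lambda(y_0)$. We have $m/2-\rho\geq3$ and $\delta t=e$. Thus in both cases \eqref{term} is at most
\[
e^{-m/2}\min(1,D/X)^3\,\Theta_\Lambda(y_0).
\]
The sum of $\min(1,D/X)^3$ over $(a,c)\in\Z\times\Z_{>0}$ converges, and it depends only on $E$.
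\end{proof}

\subsection{Prescribing the short vectors}

\begin{Thm}\label{thmembed}
There is a constant $C_1$ with the following property. Let $M$ be an even positive definite $\Z$-lattice of rank $r$, where $1\le r\le n/2-3$. Suppose that there are a positive definite integral symmetric form $(\ ,\ )_0$ on $M$ and a real number $\lambda\geq C_1\log(r+1)$ such that $Q(x)\geq\lambda(x,x)_0$ for all $x\in M$.

Then every genus of unimodular $B$-lattices of rank $n$ contains a lattice $L\supset M_B$ such that
\[
Q(x)>c_En-C_1\qquad\text{for all }x\in L\setminus M_B.
\]
\end{Thm}

\begin{proof}
The inequality between the two forms persists for their hermitian extensions to $M_B$. Apply Lemma \ref{count} to the extension of $(\ ,\ )_0$. If $C_1$ is large enough, we get
\[
\Theta_{M_B}(y_0)\le1+\sum_{j\geq1}(2r+1)^{4j}e^{-2\pi y_0\lambda j}\le2.
\]
By Lemma \ref{prim}, the genus contains a lattice $L'$ with $L'\cap W=M_B$ for some $W$. By Lemma \ref{bound}, there is a $g\in\mathbf G(\A)$ such that $L=gL'$ satisfies
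\[
\sum_{x\in L\setminus M_B}e^{-2\pi tQ(x)}\le2C_0e^{-m/2}.
\]
Each term of the sum obeys the same bound. Hence
\[
Q(x)\geq\frac m{4\pi t}-\frac{\log(2C_0)}{2\pi t}=c_En-\frac{\log(2C_0)}{2\pi t}
\]
for all $x\in L\setminus M_B$. It remains to enlarge $C_1$ if necessary.
\end{proof}

\section{Choice of parameters and final bounds}

\begin{Thm}\label{thmmain}
Let $E$ be $\Q$ or an imaginary quadratic field. There is a constant $C=C(E)$ with the following property. Let $\mathcal G$ be a genus of positive definite unimodular $B$-lattices of rank $n$, and let $\mu$ be an even integer with $C\le\mu\le c_En-C$. Then $\mathcal G$ contains a lattice $L$ of minimum $\mu$ such that
\[
\log\tau(L)\geq\mu\cdot\exp\left(-C(\log\mu)^{2/3}(\log\log\mu)^{1/3}\right).
\]
\end{Thm}

\begin{proof}
Taking $C$ large, we may assume throughout that $\mu$ is large in terms of $E$. Put
\[
d=\left\lfloor\left(\frac{\log\mu}{\log\log\mu}\right)^{1/3}\right\rfloor,
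\]
and let $q$ be the largest power of $2$ with $q^{d^2+43d}\le\mu$. Then
\[
\log q\sim(\log\mu)^{1/3}(\log\log\mu)^{2/3}.
\]
In particular $q$ exceeds any fixed power of $\log\mu$, and there is an $H$ satisfying \eqref{param}. In the notation of Section 3,
\[
N\le\mu/q^d,\qquad kw\le q^{d^2}\le\mu/q^d.
\]
We have $\log K=d^2\log q-O(d^2\log d)$ and $\log w=O(d\log q)$. The maximality of $q$ gives $d^2\log q\geq\log\mu-43d\log q-O(d^2)$. Hence
\begin{equation}\label{k}
\log k\geq\log\mu-O(d\log q+d^2\log d)=\log\mu-O\left((\log\mu)^{2/3}(\log\log\mu)^{1/3}\right).
\end{equation}
So $k\geq100$, and Theorem \ref{thmM} provides $M$ and $\varphi$.

Write $\mu=\lambda kw+\beta$, where $\lambda=2\lfloor\mu/2kw\rfloor$. Then $\lambda$ and $\beta$ are even, $0\le\beta<2kw$, and $\lambda\geq q^d$. Equip $M$ with the even form
\[
(x,y)=\lambda\,x\cdot y+\beta\,\varphi(x)\varphi(y),
\]
where $x\cdot y$ is the standard inner product of $\Z^N$. If $\varphi(x)\neq0$, then $(x,x)\geq\mu$ by Theorem \ref{thmM}.b). Equality holds for at least $e^k$ vectors, by Theorem \ref{thmM}.a). If $\varphi(x)=0$ and $x\neq0$, then Theorem \ref{thmM}.c) and $\lambda\geq40$ give
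\[
(x,x)>1.05\,\lambda kw\geq\lambda kw+2kw>\mu.
\]
So $M$ has minimum $\mu$. By Lemma \ref{minB}, so does $M_B$.

The rank $r$ of $M$ satisfies $r\le\mu/q^d\le c_En/q^d\le n/2-3$. We also have $\lambda\geq q^d\geq C_1\log(r+1)$. Apply Theorem \ref{thmembed} with $(x,y)_0=x\cdot y$. We obtain $L\in\mathcal G$ containing $M_B$, in which all vectors outside $M_B$ have norm greater than $c_En-C_1\geq\mu$. Thus $L$ has minimum $\mu$ and $\tau(L)\geq e^k$. The theorem follows from \eqref{k}.
\end{proof}

\begin{Cor}
Fix $E$ and $\varepsilon>0$. The following statements hold as $n\to\infty$, uniformly over all genera $\mathcal G$ of positive definite unimodular $B$-lattices of rank $n$.
\begin{enumerate}
\item[a)] The largest kissing number in $\mathcal G$ is $\exp(n^{1+o(1)})$. A kissing number of this size is attained by a lattice of minimum $c_En-O(1)$.
\item[b)] Let $\mu$ be even with $n^\varepsilon\le\mu\le c_En-C$. The largest kissing number among the lattices of minimum $\mu$ in $\mathcal G$ is $\exp(\mu^{1+o(1)})$.
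\end{enumerate}
\end{Cor}

\begin{proof}
The lower bounds follow from Theorem \ref{thmmain}. For the upper bound in a), a comparison of volumes gives $\tau(L)\le3^m$. For b), Lemma \ref{count} gives $\log\tau(L)\le4\mu\log(2n+1)$.
\end{proof}

\appendix
\section{The proof of Lemma \ref{glue}}

We first show that no component of a sparse compatible system is much larger than a typical $x_\gamma$.

\begin{Lem}\label{spread}
If $x$ is a compatible system with $s(x)\le K$, then $\Av_\gamma\|x_\gamma\|_0\geq(1-2d\eta)\,s(x)$.
\end{Lem}

\begin{proof}
Choose $(I,\gamma)$ with $\|x_{I,\gamma}\|_0=s(x)$. Replace the coordinates $z_j$ of $\gamma$ with $j\in I$ by independent uniform elements of $\F_q$. This does not change $x_{I,\gamma}$. By compatibility and Lemma \ref{step}, the expected value of $\|x_\gamma\|_0$ is now at least $(1-2\eta)^{|I|}s(x)$.

Next replace the other coordinates in the same way, one at a time. Suppose that $\gamma'$ is obtained from $\gamma$ by replacing $z_j$ with a uniform element $z$. Then $x_{\gamma'}=(\rho_{j,z})_*x_{\{j\},\gamma}$, and $\|x_{\{j\},\gamma}\|_0\geq\|x_\gamma\|_0$. So Lemma \ref{step} gives $\Av_z\|x_{\gamma'}\|_0\geq(1-2\eta)\|x_\gamma\|_0$. At the end $\gamma$ is uniform in $\F_q^d$, and the expected value of $\|x_\gamma\|_0$ is at least $(1-2\eta)^ds(x)$.
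\end{proof}

\begin{proof}[Proof of Lemma \ref{glue}]
We argue by induction on $s=s(x)$. The case $s=0$ is trivial, so let $0<s\le K/2$.

\smallskip
(1) \textit{An approximate lift for each $\gamma$.}
Fix $\gamma=(z_1,\dots,z_d)$. Call a point $g\in\supp x_\gamma$ \textit{good} if, for every two-element set $I$, exactly one point $y_I\in\supp x_{I,\gamma}$ satisfies $\pi_\gamma(y_I)=g$.

Every point of $\supp x_\gamma$ has at least one such preimage, since $x_\gamma=(\pi_\gamma)_*x_{I,\gamma}$. So for each $I$, at most $s-\|x_\gamma\|_0$ of these points have more than one. Write the number of good points as $s-\epsilon(\gamma)$. Then
\[
0\le\epsilon(\gamma)\le\left(1+\binom d2\right)(s-\|x_\gamma\|_0)\le d^2(s-\|x_\gamma\|_0).
\]
By Lemma \ref{spread},
\begin{equation}\label{eps}
\Av_\gamma\epsilon(\gamma)\le2d^3\eta s.
\end{equation}

Let $g$ be good, and let $j\in I$. The function $x_{\{j\},\gamma}$ is a push-forward of $x_{I,\gamma}$. Hence its support has exactly one point above $g$, namely $\pi_{\{j\},\gamma}(y_I)$. It follows that the $X_j$-component of $y_I$ is the same for all $I$ containing $j$. Call it $u_j$.

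There is a unique $u\in U$ with components $u_1,\dots,u_d$ in $X_1,\dots,X_d$ and with $\pi_\gamma(u)=g$. It satisfies $\pi_{I,\gamma}(u)=y_I$ for every two-element set $I$. Define $\nu_\gamma\in\Z^U$ by giving this point $u$ the value $x_\gamma(g)$, for each good $g$, and by giving all other points the value $0$. Then $\|\nu_\gamma\|_0=s-\epsilon(\gamma)$, and we have the following property.

\smallskip
\begin{itemize}
\item[($*$)] For $|I|\le2$, the map $\pi_{I,\gamma}$ sends $\supp\nu_\gamma$ injectively into $\supp x_{I,\gamma}$ and preserves the values of the functions. Its image misses at most $\epsilon(\gamma)$ points of $\supp x_{I,\gamma}$.
\end{itemize}

\smallskip
(2) \textit{Comparison of the lifts.}
Suppose that $\gamma$ and $\gamma'$ agree outside the $j$-th coordinate. We claim that
\begin{equation}\label{adj}
\|\nu_\gamma-\nu_{\gamma'}\|_0\le\epsilon(\gamma)+\epsilon(\gamma').
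\end{equation}
For every $I$ containing $j$, we have $x_{I,\gamma}=x_{I,\gamma'}$ and $\pi_{I,\gamma}=\pi_{I,\gamma'}$. Apply ($*$) with $I=\{j\}$. For all but at most $\epsilon(\gamma')$ points $u\in\supp\nu_\gamma$, there is a point $u'\in\supp\nu_{\gamma'}$ such that $\pi_{\{j\},\gamma}(u)=\pi_{\{j\},\gamma}(u')$. For such a pair, $\nu_\gamma(u)=\nu_{\gamma'}(u')$ and $\pi_\gamma(u)=\pi_\gamma(u')$.

Let $i\neq j$. By ($*$), the images of $u$ and $u'$ under $\pi_{\{i,j\},\gamma}$ both lie in $\supp x_{\{i,j\},\gamma}$. They both lie above $\pi_\gamma(u)$, which is good for $\gamma$. So they are equal. Thus $u$ and $u'$ have the same components in $X_1,\dots,X_d$ and the same image under $\pi_\gamma$, and therefore $u=u'$.

We have shown that $\nu_\gamma$ and $\nu_{\gamma'}$ differ at no more than $\epsilon(\gamma')$ points of $\supp\nu_\gamma$. Exchanging $\gamma$ and $\gamma'$ gives \eqref{adj}.

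Now let $\gamma$ and $\gamma'$ be independent and uniform. Pass from one to the other by changing the $d$ coordinates in order. Every intermediate point is uniform in $\F_q^d$. So \eqref{eps} and \eqref{adj} give $\Av_{\gamma,\gamma'}\|\nu_\gamma-\nu_{\gamma'}\|_0\le4d^4\eta s$. We fix $\gamma_0$ such that
\begin{equation}\label{g0}
\Av_\gamma\|\nu_\gamma-\nu_{\gamma_0}\|_0\le4d^4\eta s.
\end{equation}

\smallskip
(3) \textit{The remainder.}
Put $x'=x-A\nu_{\gamma_0}$. This is a compatible system, and $s(x')\le2s\le K$. For every $\gamma$,
\[
x'_\gamma=\bigl(x_\gamma-(\pi_\gamma)_*\nu_\gamma\bigr)+(\pi_\gamma)_*(\nu_\gamma-\nu_{\gamma_0}).
\]
By ($*$), \eqref{eps} and \eqref{g0},
\[
\Av_\gamma\|x'_\gamma\|_0\le(2d^3+4d^4)\eta s\le s/20.
\]
Lemma \ref{spread}, applied to $x'$, now gives $s(x')\le s/2$. By induction, $x'=A\nu'$ with $\|\nu'\|_0\le s$. Hence $x=A(\nu_{\gamma_0}+\nu')$, and $\|\nu_{\gamma_0}+\nu'\|_0\le2s$.
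\end{proof}

\section{An example}

We illustrate the normalizations of Section 4. Let $E=\Q$, let $L$ be even unimodular, and let $W=0$. Write $2b=a/c$ in lowest terms with $c>0$. Since $\widehat L$ is a sum of $n/2$ hyperbolic planes, the mean of $\psi(bQ(x))$ over $\widehat L$ is $c^{-n/2}$. Hence
\[
J(b,0)=2^{-n/2}c^{-n/2}(t-ib)^{-n/2}=(c\cdot2it+a)^{-n/2},
\]
where we used that $4$ divides $n/2$. In this case Lemma \ref{formula} says that the average theta series of the genus is the Eisenstein series of weight $n/2$, evaluated at $2it$. This is the identity behind the theorem of Conway and Thompson.

\end{document}
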